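\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\He}{\mathbb H^n}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Removability and rectifiability in Heisenberg groups]{On removable sets for Lipschitz harmonic functions and rectifiability in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
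We characterize the removable sets for Lipschitz harmonic functions in the Heisenberg group $\He$ among the compact sets with finite $(2n+1)$-dimensional measure and positive lower density. This class contains every compact subset of a $(2n+1)$-Ahlfors regular set. Such a set is non-removable exactly when it meets, in positive measure, an intrinsic Lipschitz graph satisfying the strong geometric lemma.

In particular, the purely unrectifiable sets in this class are removable for every $n\geq1$, and for $n\geq 2$ they are the only removable ones.

The main step is a rectifiability theorem for the sub-Laplacian of an arbitrary Lipschitz function. It does not assume that any singular integral is $L^2$-bounded.
\end{abstract}
\maketitle

\section{Introduction and preliminaries}

Much of the theory relating singular integral operators (SIOs) to rectifiability grew out of removability problems. A compact set $E\subset\R^{m+1}$ with $\cH^m(E)<\infty$ is removable for Lipschitz harmonic functions if and only if it is purely unrectifiable. In the plane this is due to Mattila, Melnikov and Verdera \cite{MMV} for Ahlfors regular sets, and to David and Mattila \cite{DM} in general. In higher dimensions it is due to Nazarov, Tolsa and Volberg \cite{NTV1,NTV2}. The difficult implication is proved in two steps. A $T(b)$ theorem turns a Lipschitz harmonic function into an $L^2$ bound for the Riesz transform on part of $E$, and this bound is then shown to force rectifiability. The second step was recently announced in higher codimension as well \cite{O}.

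We study this problem in the Heisenberg group $\He=\R^{2n}\times\R$, with product
$$(\xi,z)\cdot(\xi',z')=\Big(\xi+\xi',\,z+z'+\tfrac12\sum_{k=1}^n(\xi_k\xi'_{n+k}-\xi_{n+k}\xi'_k)\Big),$$
norm $\|(\xi,z)\|=(|\xi|^4+16z^2)^{1/4}$, metric $d(p,q)=\|q^{-1}p\|$ and dilations $\delta_r(\xi,z)=(r\xi,r^2z)$. Throughout,
$$m=2n+1.$$
We identify $a\in\R^{2n}$ with $(a,0)$, denote by $X_a$ the corresponding left invariant vector field, and put $\langle a,(\xi,z)\rangle=a\cdot\xi$. The functions $c+\langle a,\cdot\rangle$ are called \emph{affine}, and for $a\neq0$ their zero sets are the \emph{vertical planes}. We write $\nabla=(X_1,\dots,X_{2n})$, $\Delta=\sum X_k^2$ and $Z=\partial_z$. Solutions of $\Delta u=0$ are called \emph{harmonic}; they are real analytic. The fundamental solution is $\Gamma=-c_n\|\cdot\|^{1-m}$, and $\Gamma*\lambda(p)=\int\Gamma(q^{-1}p)\,d\lambda(q)$. The \emph{Riesz transform} is the SIO with kernel $\nabla\Gamma(q^{-1}p)$. It is called bounded in $L^2$ if its truncations are uniformly bounded.

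\begin{defn}
A compact set $E\subset\He$ is \emph{removable} if every Lipschitz function on an open set $O$ which is harmonic in $O\setminus E$ is harmonic in $O$.
\end{defn}

\begin{defn}
Let $\nu\in\R^{2n}$ be a unit vector. A set $\Sigma$ is an \emph{intrinsic Lipschitz graph} in direction $\nu$ if it meets each line $p\cdot\R\nu$ in exactly one point $\bar p$, and there is $c>0$ such that $B(y\cdot t\nu,c|t|)\cap\Sigma=\emptyset$ for all $y\in\Sigma$ and $t\ne0$. Put
$$\beta(y,r)^2=\inf_P\,r^{-m-2}\int_{\Sigma\cap B(y,r)}\dist(q,P)^2\,d\cH^m(q),$$
where $P$ runs over the vertical planes. We call $\Sigma$ a \emph{Carleson graph} if it satisfies the strong geometric lemma:
\begin{equation}\label{sgl}
\int_0^R\int_{\Sigma\cap B(y_0,R)}\beta(y,r)^2\,d\cH^m(y)\frac{dr}r\le MR^m,\qquad y_0\in\Sigma,\ R>0 .
\end{equation}
A set is \emph{purely unrectifiable} if it meets every intrinsic Lipschitz graph in $\cH^m$ measure zero.
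\end{defn}

For $1$-Ahlfors regular subsets of $\mathbb H^1$, Chousionis, Li and Zhang \cite{CLZ}, building on \cite{CL,FO1}, showed that one SIO detects uniform rectifiability; see also \cite{Zh}. Their argument uses the positivity of the kernel. The dimension relevant to removability is $m$, and there the known results concern special sets. Chousionis and Mattila \cite{CM} proved that $\cH^m$-null sets are removable and found removable self-similar sets of positive measure; see \cite{CMT} for Carnot groups. Graphs with additional regularity are non-removable \cite{CFO,FO2,CLZ2}. Chousionis, Li and Young proved that for $n\ge2$ every intrinsic Lipschitz graph satisfies \eqref{sgl} \cite{CLY1}, whereas in $\mathbb H^1$ both \eqref{sgl} and the boundedness of the Riesz transform can fail \cite{CLY2}.

Our main result is the following characterization.

\begin{thm}\label{main}
Let $n\geq1$ and let $E\subset\He$ be compact. Assume that $\cH^m(E)<\infty$ and
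\begin{equation}\label{lower}
\liminf_{r\to0}r^{-m}\cH^m(E\cap B(y,r))>0\quad\text{for $\cH^m$-a.e. }y\in E .
\end{equation}
Then the following are equivalent.
\begin{enumerate}
\item $E$ is not removable.
\item $\cH^m(E\cap\Sigma)>0$ for some Carleson graph $\Sigma$.
\item There is a compact $E'\subset E$ of positive measure, with $\cH^m(E'\cap B(p,r))\lesssim r^m$ for all balls, such that the Riesz transform is bounded in $L^2(\cH^m|_{E'})$.
\end{enumerate}
\end{thm}

Together with \cite{CLY1}, this gives the Heisenberg counterpart of the Euclidean theorem for these sets.

\begin{cor}
Let $E$ be as in Theorem \ref{main}, for instance a compact subset of an $m$-Ahlfors regular set. If $E$ is purely unrectifiable, then it is removable. If $n\ge2$, the converse also holds.
\end{cor}

Our proof uses \eqref{lower} in an essential way, and we make no claim without it. The implication (3)$\Rightarrow$(1) is known \cite{CFO,CLZ2}, and (2)$\Rightarrow$(3) is proved in Section \ref{sec:conv}. The heart of the paper is (1)$\Rightarrow$(2), which follows from the next theorem.

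\begin{thm}\label{structure}
Let $u$ be Lipschitz on an open subset of $\He$, and suppose that $\mu=\Delta u$ is a signed Radon measure. Then countably many Carleson graphs cover $|\mu|$-almost all points $y$ with
\begin{equation}\label{dens}
0<\liminf_{r\to0}\frac{|\mu|(B(y,r))}{r^m}\le\limsup_{r\to0}\frac{|\mu|(B(y,r))}{r^m}<\infty .
\end{equation}
\end{thm}

The Euclidean scheme does not apply here. The kernel $\nabla\Gamma$ is not antisymmetric, so a bound on $\nabla u$ does not supply the adjoint testing condition of a $T(b)$ theorem. Moreover, the components of $\nabla u$ need not be harmonic where $u$ is.

We argue with $u$ itself. In Section \ref{sec:blow} we select an extremal slope among the affine functions that support a blow-up of $u$. We show that it is attained on one side of a flat blow-up, and we take such a blow-up of least density. In Section \ref{sec:stop} we run a stopping time from a scale where $u$ is close to this blow-up. The points that never stop lie on a Carleson graph. Minimality of the density shows that most other points stop because the slope on the distinguished side has changed. If almost every point stopped, a harmonic barrier, built in Sections \ref{sec:half} and \ref{sec:bar}, would touch $u$ at such a place. In Section \ref{sec:proof} we show that this contradicts extremality.

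Several tools are borrowed. The use of blow-ups follows Preiss \cite{P}, the touching arguments are in the spirit of Bony \cite{B} and Caffarelli \cite{Ca}, and the stopping time is modelled on David and Semmes \cite{DS}. Other sources are named where they are used.

\medskip
We finish with some facts about a graph $\Sigma$ in direction $\nu$. Write $x=\langle\nu,\cdot\rangle$, $X=X_\nu$, $W=\{x=0\}$ and $\Omega=\{y\cdot t\nu:y\in\Sigma,\,t>0\}$. The measure $\sigma=X\one_\Omega$ is the image of Lebesgue measure on $W$ under $p\mapsto\bar p$. It is $m$-Ahlfors regular and comparable to $\cH^m|_\Sigma$ \cite{FS,CLY1}. Put $b(y,r)=\sum_{k\ge0}2^{-k}\beta(y,2^kr)$. If \eqref{sgl} holds, it also holds for $b$, with constant $CM$.

\begin{lem}\label{graph}
\textup{(i)} For Lipschitz $\psi$, $y\in\Sigma$ and $r>0$ there is a constant $c$ with
$$\frac1r\int_{\Omega\cap B(y,r)}|\psi-c|^2+\int_{B(y,r)}|\psi-c|^2\,d\sigma\lesssim r\int_{\Omega\cap B(y,Cr)}|\nabla\psi|^2 .$$
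\textup{(ii)} We have $\beta(y,r)^2\approx\inf_Lr^{-m-2}\int_{B(y,r)}|x-L|^2d\sigma$, where $L$ runs over the affine functions with $XL=0$.

\noindent\textup{(iii)} Suppose $0\in\Sigma$, let $L$ be optimal for $B(0,1)$, and put $\sigma_L=X\one_{\{x>L\}}$. If $|k|+(1+\|p\|)|Xk|\le(1+\|p\|)^{-m-1}$, then $|\int k\,d\sigma-\int k\,d\sigma_L|\lesssim b(0,1)$.
\end{lem}

\begin{proof}
For large $K$, the set $B(y,2r)\cdot Kr\nu$ lies in a ball of radius $C\sqrt K r$ about $y\cdot Kr\nu$, which is deep inside $\Omega$. Apply the Poincar\'e inequality \cite{J} there and integrate $X\psi$ along lines. This gives (i).

On affine functions with $XL=0$, the norm of $L^2(\sigma|_{B(0,1)})$ is comparable to the size of the coefficients. Hence a plane which approximates $\Sigma$ well is uniformly transversal to $\nu$, and (ii) follows. Comparing the optimal functions at consecutive scales in the same way, we find that $\Omega\triangle\{x>L\}$ has measure $\lesssim2^{l(m+1)}\sum_{0\le i\le l+C}\beta(0,2^i)$ in $B(0,2^l)$. The difference in (iii) is at most the integral of $|Xk|$ over this set.
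\end{proof}

\section{A flat blow-up with extremal slope}\label{sec:blow}

Let $u$ be as in Theorem \ref{structure}, extended to a Lipschitz function on $\He$. Let $A$ be a Borel set on which \eqref{dens} holds, with $|\mu|(A)>0$. By exhaustion, it suffices to find one Carleson graph which meets $A$ in positive $|\mu|$ measure. Shrinking $A$ and changing the sign of $u$, we may assume that $\mu\ge0$ on $A$. Put
$$u_{y,r}(p)=r^{-1}\big(u(y\cdot\delta_rp)-u(y)\big).$$
These functions lie in a compact metric space, for locally uniform convergence. Let $\cT(y)$ be the set of their limits as $r\to0$.

Choose a compact $F_1\subset A$ of positive measure such that
\begin{equation}\label{F1}
|\mu|(B(y,r))\approx r^m,\qquad y\in F_1,\ r\le r_0 .
\end{equation}
By the density theorem and Fubini's theorem, for $|\mu|$-a.e.\ $y\in F_1$,
\begin{equation}\label{marc}
\frac{|\mu|(B(y,r)\setminus F_1)}{r^m}+\int_{B(y,r)}\frac{\dist(q,F_1)}{d(y,q)^{m+1}}\,d|\mu|(q)\longrightarrow0\quad\text{as }r\to0 .
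\end{equation}
The theorems of Egorov and Lusin give a compact $F\subset F_1$ of positive measure on which \eqref{marc} is uniform, $\dist(u_{y,r},\cT(y))\to0$ uniformly, and $y\mapsto\cT(y)$ is continuous for the Hausdorff distance. Fix $y_0\in F$ with $|\mu|(B(y_0,r)\setminus F)=o(r^m)$, and let $\cT=\cT(y_0)$. For $v\in\cT$ write $\mu_v=\Delta v$ and $E_v=\supp\mu_v$.

\begin{lem}\label{tangent}
If $y_j\in F$, $y_j\to y_0$ and $r_j\to0$, then a subsequence of $u_{y_j,r_j}$ converges to some $v\in\cT$. Along it, the rescalings of $\mu$ and of $|\mu|$ converge weakly to $\mu_v$, and those of $F_1$ converge locally to $E_v$. The measures $\mu_v$, $v\in\cT$, are positive and uniformly $m$-Ahlfors regular, and $0\in E_v$. Finally, $v_{p,r}\in\cT$ whenever $v\in\cT$, $p\in E_v$ and $r>0$.
\end{lem}

\begin{proof}
All but the last claim follow from \eqref{F1}, \eqref{marc} and the choice of $F$. If $v=\lim u_{y_0,r_j}$ and $p\in E_v$, the choice of $y_0$ gives points $y_j\in F$ whose rescalings tend to $p$. Then $v_{p,r}=\lim u_{y_j,rr_j}\in\cT$.
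\end{proof}

Let $\mathcal K$ be the compact set of $a\in\R^{2n}$ such that $v\ge\langle a,\cdot\rangle$ on $\He$ for some $v\in\cT$. If $\phi$ is smooth and $v-\phi$ has a local minimum at $p\in E_v$, then blowing up at $p$ shows that $\nabla\phi(p)\in\mathcal K$. This does occur. Indeed, let $\phi$ be the harmonic function in $B(0,1)$ with the boundary values of $v$. Then $v-\phi$ has a negative minimum, which is attained on $E_v$ by the strong maximum principle.

Let $\ell$ be a point of $\mathcal K$ farthest from some fixed point outside $\mathcal K$. Subtracting $\langle\ell,\cdot\rangle$ from $u$, we may assume that $\ell=0$. Since $\mathcal K$ lies in a ball with $0$ on its boundary, there are a unit vector $e$ and $c_0>0$ such that $e\cdot a\le-c_0|a|^2$ on $\mathcal K$. Thus, for $v\in\cT$,
\begin{equation}\label{visc}
v-\phi\text{ has a local minimum at }p\in E_v\quad\Longrightarrow\quad X_e\phi(p)\le-c_0|\nabla\phi(p)|^2 .
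\end{equation}
Call $v\in\cT$ \emph{one-phase} if it is constant on a nonempty open set, or equivalently on a component of $\He\setminus E_v$.

\begin{lem}\label{exist}
The family $\cT$ contains a one-phase function.
\end{lem}

\begin{proof}
Suppose not. By compactness and the strong maximum principle, there is $\kappa>0$ such that
\begin{equation}\label{drop}
\inf_{B(q,\rho/2)}v\le v(q)-\kappa\rho,\qquad v\in\cT,\quad\rho=\dist(q,E_v)>0 .
\end{equation}
After a unitary rotation, $e$ is the first coordinate vector. Since $0\in\mathcal K$, there is $v\in\cT$ with $v\ge0=v(0)$. By \eqref{drop}, $v\ge\kappa\dist(\cdot,E_v)$.

The set $E_v$ is porous, so for each $R$ there is a unit ball which misses $E_v$ and lies within bounded distance of $Re$. Translate its centre to $0$. Now $v\ge\kappa/2$ on $B(0,1/2)$, and $v$ vanishes at a point $q_0=q_1\cdot(-Re)$ with $\|q_1\|\lesssim1$.

On $\{\xi_1\le0\}$ put $s=1-\xi_1$, $w=\xi_{n+1}$ and $\zeta=z-\xi_1w/2$, and let $\xi'$ consist of the other $2n-2$ horizontal coordinates. For $\eta>0$ define
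$$\Phi=\frac1{c_0}\Big(\frac{w^2+|\xi'|^2}s-\frac{3w\zeta}{s^2}+\frac{3\zeta^2}{s^3}\Big)-\eta\xi_1 .$$
The bracket is positive definite in $(w,\zeta,\xi')$. Since $X_1\zeta=-w$ and $X_{n+1}\zeta=0$,
$$X_1\Phi=\frac1{c_0}\Big[\Big(\frac{2w}s-\frac{3\zeta}{s^2}\Big)^2+\frac{|\xi'|^2}{s^2}\Big]-\eta,\qquad X_{n+1}\Phi=\frac1{c_0}\Big(\frac{2w}s-\frac{3\zeta}{s^2}\Big).$$
The remaining components of $\nabla\Phi$ form the vector $2\xi'/(c_0s)$ plus a vector orthogonal to $\xi'$. Hence
\begin{equation}\label{hj}
X_e\Phi<c_0|\nabla\Phi|^2 .
\end{equation}

Fix a small $c>0$. We have $\Phi(q_0)\lesssim R^{-1}+\eta R$, so we can choose $R$ and then $\eta<c$ with $\Phi(q_0)<c$. The set $\{\xi_1\le0,\ \Phi\le c\}$ is compact, $|\nabla\Phi|\lesssim\sqrt c$ on it, and its part in $\{\xi_1\ge-1/8\}$ lies in $B(0,1/2)$. Therefore $v+\min(\Phi,c)$ attains its minimum over $\{\xi_1\le0\}$ at a point $q$ with $v(q)+\Phi(q)<c$. This point satisfies $\xi_1(q)<-1/8$ and $\dist(q,E_v)\le c/\kappa$. For small $c$, \eqref{drop} forces $q\in E_v$. Then \eqref{visc}, with $\phi=-\Phi$, contradicts \eqref{hj}.
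\end{proof}

We use two results of Franchi, Serapioni and Serra Cassano \cite{FSSC} on sets $\Omega$ of locally finite perimeter. At $|\nabla\one_\Omega|$-almost every point, $\Omega$ blows up to the vertical half-space with the same inner normal, and the perimeter measures converge. Also, a set with constant inner normal is a vertical half-space.

Let $v$ be constant on a component $\Omega$ of $\He\setminus E_v$. Since $\partial\Omega\subset E_v$, we have $|\nabla\one_\Omega|\lesssim\mu_v$. Let $1/\theta$ be the density of $|\nabla\one_\Omega|$ with respect to $\mu_v$, and let $N$ be the inner normal. At $|\nabla\one_\Omega|$-a.e.\ point, any blow-up of $v$ vanishes on $\{\langle N,\cdot\rangle>0\}$, and its sub-Laplacian is $\theta$ times the perimeter of this half-space. It therefore equals $\theta\langle N,\cdot\rangle_-$, where $t_-=\max(-t,0)$.

The functions of this form in $\cT$ thus make up a nonempty compact set, on which $\theta\gtrsim1$. For each of them $-\theta N\in\mathcal K$, and so
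\begin{equation}\label{trans}
e\cdot N\ge c_0\theta\gtrsim1 .
\end{equation}
Choose one with the least $\theta$, call its normal $\nu$, and divide $u$ by this $\theta$. With $x=\langle\nu,\cdot\rangle$ and $X=X_\nu$, we now have
$$x_-\in\cT,\qquad e\cdot\nu>0 .$$
From here on, implicit constants may depend on $n$, $e\cdot\nu$, the Lipschitz constant of $u$, and the constants in \eqref{F1}. Let $\cT_0$ be the compact set of those $v\in\cT$ which are constant on $B(\nu,1/2)$.

\begin{lem}\label{calib}
A one-phase function $v$ is constant on exactly one component $\Omega_v$ of $\He\setminus E_v$. It satisfies $\mu_v\ge X\one_{\Omega_v}$, with equality only if $v=x_-$. The map $v\mapsto\one_{\Omega_v}$ is continuous from $\cT_0$ to $L^1_{\rm loc}$.
\end{lem}

\begin{proof}
Let $\Omega$ be any such component. By \eqref{trans}, $X_a\one_\Omega\ge0$ for all $a$ near $e$. The product map $\R^{2n}\times\R^{2n}\to\He$ is a submersion at $(e/2,e/2)$. Hence $\Omega$ contains almost all of a left translate of a cone $\bigcup_{t>0}B(te,ct)$. Any two such translates intersect, which proves uniqueness.

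By our normalization $\theta\ge1$, so $\mu_v\ge|\nabla\one_{\Omega_v}|\ge X\one_{\Omega_v}$. If equality holds, then $\Omega_v$ has constant normal $\nu$, so it is a half-space with boundary $E_v\ni0$. Then $v=x_-$.

If $v_k\to v$ in $\cT_0$, then $E_{v_k}\to E_v$ locally. So each compact subset of $\Omega_v$ eventually lies in $\Omega_{v_k}$. A closed ball in another component cannot lie in infinitely many $\Omega_{v_k}$, because $v$ is not constant on it. Since $E_v$ is Lebesgue null, continuity follows.
\end{proof}

\section{An oblique derivative problem in a half-space}\label{sec:half}

Let $U=\{x>0\}$. In the coordinates $p=w\cdot x\nu$, $w\in W$, the operator $\Delta$ is $\partial_x^2$ plus an operator in $w$ with polynomial coefficients. Suppose that a harmonic function in $U$ extends across $W$ as a distribution, and mollify it by left translations from $W$. The result is smooth in $w$, and each use of the equation gains two derivatives in $x$. It is therefore smooth up to $W$, and it has polynomial growth if the distribution is tempered.

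The next estimate is of a classical type \cite{KN}.

\begin{lem}\label{reg}
Let $a\cdot\nu>0$. Let $V$ be harmonic in $U\cap B(0,2)$ and smooth up to $W$, with $X_aV=0$ on $W$. Then $\|V\|_{C^k(U\cap B(0,1))}\lesssim_{k,a}\|V\|_{L^2(U\cap B(0,2))}$ for all $k$. In particular, a solution in all of $U$ with polynomial growth is a polynomial.
\end{lem}

\begin{proof}
We may write $X_a=X+T$, with $T$ tangent to $W$. For a cutoff $\zeta$,
$$\int_U\zeta^2|\nabla V|^2+2\int_U\zeta V\nabla\zeta\cdot\nabla V=\int_W\zeta^2V\,TV=-\int_WV^2\zeta\,T\zeta=\int_UX(V^2\zeta\,T\zeta).$$
Thus $\|\nabla V\|_2\lesssim\|V\|_2$, where here and below the domain shrinks slightly at each step.

Let $\tau_t$ denote left translation along a one-parameter subgroup of $W$. It moves the points of $B(0,2)$ by $O(|t|^{1/2})$. The Poincar\'e inequality and Lemma \ref{graph}(i), on balls of that radius, give $\|(\tau_t-1)V\|_2\lesssim|t|^{1/2}\|V\|_2$. Since $(\tau_t-1)V$ is again a solution, $\|(\tau_t-1)^3V\|_2\lesssim|t|^{3/2}\|V\|_2$. Marchaud's inequality now gives $\|(\tau_t-1)V\|_2\lesssim|t|\,\|V\|_2$.

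So the right invariant derivatives of $V$ along $W$ are bounded in $L^2$. They are solutions too, and we can iterate. The equation controls the derivatives in $x$, and Sobolev embedding finishes the estimate. The last claim follows by scaling.
\end{proof}

Let $\cP$ be the space of finite sums $\psi(p)=\sum c_k\Gamma(q_k^{-1}p)$ with $x(q_k)<0$ and $\sum c_k=0$. They satisfy $|\nabla^l\psi|\lesssim\|p\|^{-m-l}$ at infinity. By the divergence theorem,
\begin{equation}\label{mean0}
\int_P\nabla\psi=0\quad\text{if all the poles lie on one side of the vertical plane }P .
\end{equation}
For $\gamma\in(0,1/8]$ and $Y\subset\He$ put
$$[h]_Y=\sup_{p\in Y}(1+\|p\|)^{m+1/2}\Big(|h(p)|+\sup_{q\in Y,\ 0<d(p,q)\le1}\frac{|h(p)-h(q)|}{d(p,q)^\gamma}\Big).$$
Let $\mathcal X$ be the closure of $C_c^\infty(W)$ for the norm $[\,\cdot\,]_W$.

\begin{lem}\label{runge}
The functions $X_e\psi|_W$, $\psi\in\cP$, are dense in $\{h\in\mathcal X:\int_Wh=0\}$.
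\end{lem}

\begin{proof}
Let $\lambda\in\mathcal X^*$ annihilate them. We must show that $\lambda$ is a constant function. Since $\cP$ is invariant under left translations from $W$, we may replace $\lambda$ by its mollifications. Fix $q_0$ with $x(q_0)<0$, and define a tempered distribution on $\He$ by
$$\rho(\zeta)=\lambda\Big(X_e\Big[\Gamma*\zeta-\Big(\int\zeta\Big)\Gamma(q_0^{-1}\,\cdot\,)\Big]\Big).$$
It vanishes on $\{x<0\}$ and satisfies $\rho(\Delta\zeta)=\int_W\lambda\,X_e\zeta$. The construction commutes with mollification. So in $U$ the distribution $\rho$ is a harmonic function of polynomial growth, smooth up to $W$. It has no part supported on $W$, because $\Delta\rho$ has order at most one in $x$.

Write $X_e=e_1X+T$, with $e_1>0$ and $T$ tangent to $W$. Green's formula gives $\rho=-e_1\lambda$ and $X\rho=-T\lambda$ on $W$. Hence $(e_1X-T)\rho=0$ there. By Lemma \ref{reg}, $\rho$ is a polynomial, and so is $\lambda$. For $h\in C_c^\infty(W)$ and $R\ge1$, the functions $R^{-m-1/2}h\circ\delta_{1/R}$ are bounded in $\mathcal X$. Testing $\lambda$ on them shows that it has degree zero.
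\end{proof}

\section{A stopping time which produces a Carleson graph}\label{sec:stop}

Choose scales tending to zero, indexed by $j$, along which the blow-ups of $u$ at $y_0$ converge to $x_-$. We now write $u,\mu,F_1$ for the $j$-th rescalings, and $F$ for the part of the $j$-th rescaling of $F$ in $\overline B(0,2)$. The symbol $o(1)$ refers to $j\to\infty$, and $j$ is always large. All statements about $u$ and $\mu$ concern a fixed large ball and bounded radii. Then
\begin{equation}\label{top}
u\to x_-,\qquad|\mu|(B(0,2)\setminus F)\to0,\qquad F\to W\cap\overline B(0,2).
\end{equation}
The quantity in \eqref{marc} is $o(1)$, uniformly in $y\in F$ and $r$. Lemma \ref{tangent} applies to $u_{y,r}$ for any choice of $y=y_j\in F$ and bounded $r=r_j$.

\subsection{The construction}
Let $\ve,\omega>0$ be small, let $\Lambda$ be large, let $0<r_*\le1/j$, and put $\tau=\sqrt\ve$. For every dyadic $r\le1$ fix a maximal $r$-separated subset of $F$. A \emph{pair} $(y,r)$ consists of such an $r$ and a point of this subset. We call the pair
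\begin{itemize}
\item \emph{flat} if $|u_{y,r}-x_-|\le\ve$ on $B(0,10)$;
\item \emph{calm} if the oscillation of $u_{y,r}$ on $B(\nu,1/2)$ is at most $\omega$;
\item \emph{good} if it is flat and calm, and \emph{bad} otherwise.
\end{itemize}
By \eqref{top}, bad pairs have $r=o(1)$, and the flatness inequality also holds for bounded $r\ge1$. For each bad pair, use the pigeonhole principle to choose $\rho=\rho(y,r)\in[4r,5r]$ with
\begin{equation}\label{shell}
|\mu|\big(\{q:|d(q,y)-\rho|\le2r/\Lambda\}\big)\lesssim r^m/\Lambda .
\end{equation}
Define the $1$-Lipschitz functions
$$D_0(p)=\max\Big\{\dist(p,F),\ \sup_{(y,r)\text{ bad}}\big(\rho(y,r)-d(p,y)\big)\Big\},\qquad D=\max(D_0,r_*).$$
If $r$ is dyadic and $D(p)\le r\le1$, there is a pair $(y,r)$ with $d(p,y)\le2r$. Since $D(y)\le3r$, it is good. In other words,
\begin{equation}\label{good}
\text{there is a good pair near $p$ at each scale above }D(p).
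\end{equation}

Call a bad pair \emph{active} if $D(y)=\rho(y,r)$. If $D(p)>\max(r_*,\dist(p,F))$, then the supremum is attained, and any pair attaining it is active. The balls $B(y,r/2)$ of the active pairs have bounded overlap, so
\begin{equation}\label{active}
\sum_{(y,r)\text{ active}}r^m\lesssim1 .
\end{equation}

Take a Whitney cover of $\He$ by balls $B_i=B(p_i,r_i)$, where $r_i=D(p_i)/100$ and the balls $10B_i$ have bounded overlap. Let $\theta_i$ be a subordinate smooth partition of unity, with $|\nabla^l\theta_i|\lesssim r_i^{-l}$. Let $y_i$ be a point of $F$ nearest to $p_i$, and put
$$g=\sum_ix(y_i)\theta_i,\qquad f=x-g,\qquad\Sigma=\{f=0\},\qquad\Omega=\{f>0\}.$$

Suppose that $(y,r)$ is flat, $q\in F_1\cap B(y,5r)$, and $t=|x(q)-x(y)|\ge\ve r$. Test $\Delta u$ with a bump function on $B(q,t)$. The result is $\gtrsim t^m$ by \eqref{F1} and \eqref{marc}, and it is $\lesssim\ve rt^{m-1}$ by flatness. So $t\lesssim\ve r$. With \eqref{good}, this gives
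\begin{gather}
|g|\le\ve,\qquad|\nabla g|\lesssim\ve,\qquad|\nabla^2g|\lesssim\ve/D,\qquad|f|\lesssim D,\qquad|f|\lesssim\ve D\ \text{ on }F_1,\label{g}\\
u=\text{const}+(x-g(p))_-+O(\ve D(p))\quad\text{on }B(p,D(p)).\label{flat}
\end{gather}
In particular, $\Sigma$ is an intrinsic Lipschitz graph in direction $\nu$. Define the slab
$$\cS=\{|f|<2\tau D\},\qquad I=\{i:B_i\cap\cS\neq\emptyset\}.$$
For $i\in I$ we have $\sigma(2B_i)\approx r_i^m$. Testing \eqref{flat} with a bump function also gives
\begin{equation}\label{mass}
|\mu|\big(B(p,D(p)/10)\big)\gtrsim D(p)^m,\qquad p\in\cS .
\end{equation}

\subsection{The Carleson estimate}

\begin{prop}\label{carl}
If $\ve$ is small and $j$ is large, then $\Sigma$ satisfies \eqref{sgl} with $M\lesssim\tau$, uniformly in $r_*$. Moreover, $\{D_0=0\}$ is contained in a Carleson graph.
\end{prop}

We use an iteration of Campanato type. For $y\in\Sigma$, let $a$ be the mean of $\nabla u$ on $\Omega\cap B(y,r)$, and put
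$$\cE(y,r)^2=r^{-m-1}\int_{\Omega\cap B(y,r)}|\nabla u-a|^2 .$$
Let $\alpha(y,r)$ be the least number such that, for some $c\in\R$ and all Lipschitz $\psi$ supported in $B(y,r)$,
$$\Big|\int_\Omega(\nabla u-a-c\nu)\cdot\nabla\psi\Big|\le\alpha(y,r)\,r^{(m+1)/2}\|\nabla\psi\|_{L^2(\Omega)} .$$

\begin{lem}\label{decay}
There are $\vartheta\in(0,1)$ and $C$ such that, for small $\ve$ and any Lipschitz function $u$,
$$\cE(y,\vartheta r)\le\tfrac12\cE(y,r)+C\alpha(y,r).$$
\end{lem}

\begin{proof}
Fix a small $\vartheta$ and suppose that the claim fails. After rescaling, we get a sequence with $y=0$, $r=1$, $\ve\to0$, $\cE(0,1)=1$, $\alpha\to0$ and $\cE(0,\vartheta)>1/2$. Testing with one fixed $\psi$ shows that $c$ is bounded.

Let $V_k$ be the functions $u-\langle a+c\nu,\cdot\rangle$ of the sequence, minus suitable constants. By Lemma \ref{graph}(i) and Rellich's theorem, a subsequence converges in $L^2_{\rm loc}(U\cap B)$, for a fixed ball $B$ about $0$, to a weak solution $V$ of the homogeneous Neumann problem. Integration along $X$-lines shows that the integral of $V_k^2$ over a boundary layer of width $s$ is $O(s)$. So the zero extensions of $V_k|_\Omega$ converge in $L^2(B)$.

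By mollification and Lemma \ref{reg}, $|V-L|\lesssim\|p\|^2$ near $0$ for an affine $L$ with $XL=0$. Now
\begin{equation}\label{normal}
\nabla\one_\Omega=\mathbf n\,\sigma,\qquad\mathbf n=\nabla f/Xf=\nu+O(\ve),\qquad\mathbf n\cdot\nu=1 .
\end{equation}
Hence $|\int_\Omega\nabla L\cdot\nabla\psi|\lesssim\ve\int|\psi|\,d\sigma\lesssim\ve\|\nabla\psi\|_{L^2(\Omega)}$. Take $\psi=\zeta^2(V_k-L)$, where $\zeta$ is a cutoff at scale $\vartheta$. We obtain
$$\int_{\Omega\cap B(0,\vartheta)}|\nabla(V_k-L)|^2\lesssim\vartheta^{-2}\int_{\Omega\cap B(0,2\vartheta)}|V_k-L|^2+o(1)\lesssim\vartheta^{m+3}+o(1).$$
Thus $\limsup\cE(0,\vartheta)\lesssim\vartheta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{carl}]
By \eqref{g}, $\beta(y,r)\lesssim\ve r/D(y)$ for $r\le D(y)$, and $\beta(y,r)\lesssim\ve/r$ for $r\ge1$. So we fix a ball $B^0$ centred on $\Sigma$, of radius $R\lesssim1$, and consider only $y\in\Sigma\cap B^0$ and $D(y)\le r\le R$. Only the balls $B_i$ meeting $2B^0$ will be used; they have $r_i\lesssim R$.

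\emph{Step 1: local bounds.} Put $w_i=\tau r_i^m$ for $i\in I$, and $w_i=|\mu|(B_i)$ otherwise. In the second case $B_i$ misses $F_1$. By \eqref{marc}, the $w_i$ form a Carleson sequence:
\begin{equation}\label{w}
\sum_{B_i\subset B(q,s)}w_i\lesssim\tau s^m .
\end{equation}
Let $\mathcal L(\psi)=\int_\Omega\nabla u\cdot\nabla\psi$. We claim that, for $\psi$ supported in $B_i$,
\begin{equation}\label{local}
|\mathcal L(\theta_i)|\lesssim w_i,\qquad|\mathcal L(\psi)|\lesssim(r_iw_i)^{1/2}\|\nabla\psi\|_{L^2(\Omega)} .
\end{equation}
Let $i\in I$. The error term in \eqref{flat} has size $O(\ve r_i)$, and its sub-Laplacian has mass $O(r_i^m)$. Integration by parts gives $\int_{\Omega\cap B_i}|\nabla u|^2\lesssim\ve r_i^{m+1}$, and \eqref{local} follows. The same argument at larger scales shows that $\cE(y,r)^2+|a|^2\lesssim\ve$ for $r\gtrsim D(y)$.

If $i\notin I$, we may assume that $B_i\subset\Omega$. Then $\mathcal L(\theta_i)=-\int\theta_i\,d\mu$. The harmonic replacement $H$ of $u$ in $B_i$ satisfies
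$$\int_{B_i}|\nabla(u-H)|^2=\int_{B_i}(H-u)\,d\mu\lesssim r_iw_i .$$
This proves \eqref{local}.

\emph{Step 2: the numbers $\alpha$.} There are finitely many dyadic systems on $\Sigma$ such that each surface ball lies in a cube of comparable size from one of them \cite{HK}. Fix a system. Choose cubes $Q_i$ of size $\approx r_i$ at distance $\lesssim r_i$ from $p_i$, and put
$$G=\sum_i\mathcal L(\theta_i)\,\frac{\one_{Q_i}}{\sigma(Q_i)} .$$
By \eqref{w} and \eqref{local}, $\|G\|^2_{L^2(\sigma)}\lesssim\tau^2R^m$.

Suppose that $\Sigma\cap B(y,Cr)$ lies in a cube $Q^*$ of this system, of size $\approx r$. Let $\psi$ be supported in $B(y,r)$, and let $\psi_i$ be its mean on $Q_i$. Then, for a constant $c'$ independent of $\psi$,
$$\mathcal L(\psi)=\sum_{Q_i\subset Q^*}\mathcal L\big(\theta_i(\psi-\psi_i)\big)+\int\psi\,(G-c')\,d\sigma .$$
By \eqref{normal}, $-\int_\Omega(a+c\nu)\cdot\nabla\psi=\int\psi\,(a\cdot\mathbf n+c)\,d\sigma$. Choose $c$ so that $G-c'+a\cdot\mathbf n+c$ has mean zero on $Q^*$, and expand this function in martingale differences $\mathbb D_Q$. Put
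$$W_Q=\|\mathbb D_QG\|_2^2+\|\mathbb D_Q\mathbf n\|_2^2+\sum_{Q_i=Q}w_i .$$
By Lemma \ref{graph}(i) and \eqref{local}, the terms belonging to a cube $Q\subset Q^*$ of size $\ell(Q)$ contribute at most $C(\ell(Q)W_Q)^{1/2}\|\nabla\psi\|_{L^2(\Omega\cap B_Q)}$. Here $B_Q$ is a ball of radius $C\ell(Q)$ about $Q$. These balls have bounded overlap in each generation, so the Cauchy--Schwarz inequality gives
$$\alpha(y,r)^2\,r^m\lesssim\sum_{Q\subset Q^*}\Big(\frac{\ell(Q)}r\Big)^{1/2}W_Q .$$
The sum of $W_Q$ over all the cubes involved is $\lesssim\tau R^m$. Hence $\iint\alpha^2\,d\sigma\,dr/r\lesssim\tau R^m$ over the region under consideration.

\emph{Step 3: conclusion.} Square the inequality of Lemma \ref{decay} and integrate over $D(y)\le r\le R$. Since $\cE^2\lesssim\ve$ at the top scales, we get $\iint\cE^2\,d\sigma\,dr/r\lesssim\tau R^m$. The same proof applies to $u+x$ on $\{f<0\}$; call its excess $\cE'$.

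By Lemma \ref{graph}(i), the traces of $u$ and $u+x$ on $\Sigma\cap B(y,r)$ are close to affine functions with slopes $O(\tau)$. The errors, in quadratic mean, are $Cr\cE(y,Cr)$ and $Cr\cE'(y,Cr)$. The difference of the two traces is $x$, so
$$\beta(y,r)\lesssim\cE(y,Cr)+\cE'(y,Cr).$$
This proves \eqref{sgl}.

Finally, fix $j$ and let $r_*\to0$. Along a subsequence the functions $g$ converge locally uniformly. By \eqref{g}, the limit graph contains $\{D_0=0\}$. It satisfies \eqref{sgl} by Fatou's lemma, applied in the coordinates of $W$.
\end{proof}

\subsection{Flatness is rarely lost first}

\begin{lem}\label{rare}
Fix $\ve$ and $\Lambda$, and let $r_*\le1/j$ be chosen arbitrarily for each $j$ and $\omega$. For every $\eta>0$ there is $\omega>0$ such that, for infinitely many $j$, the sum of $r^m$ over the active non-flat pairs with $y\in B(0,9/8)$ is at most $\eta$.
\end{lem}

\begin{proof}
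Otherwise we can let $\omega=\omega_j\to0$ so slowly that the sum exceeds $\eta$ and bad pairs still have $r=o(1)$. Every limit of $u_{y,r}$ along good pairs now belongs to $\cT_0$.

For each $i\in I$ with $B_i$ meeting $B(0,2)$, take a good pair near $B_i$ of comparable size, and an element $v$ of $\cT_0$ nearest to $u_{y,r}$. Put $\Omega_i=y\cdot\delta_r\Omega_v$. Define $\chi=\sum\theta_i\one_{\Omega_i}$ on $\cS$, and $\chi=\one_\Omega$ off $\cS$. Consider the distribution
$$\lambda=|\mu|-X\chi .$$

Suppose that $u_{y,r}\to v$ along pairs with $D(y)\lesssim r\to0$ and $y\in B(0,7/4)$. By \eqref{good}, $v$ is a bounded translate and dilate of an element of $\cT_0$. We claim that the rescalings of $\chi$ tend to $\one_{\Omega_v}$ in $L^1_{\rm loc}$.

It suffices to check this on a small ball away from $E_v$. There the rescaled $D$ is bounded above and below. On the part of the ball in $\cS$, the claim follows from the continuity in Lemma \ref{calib}. A point above $\cS$ is joined to the ball $B(y'\cdot r'\nu,r'/2)$ of a nearby good pair $(y',r')$ by a path which stays away from $F_1$, by \eqref{g}. So in the limit it lies in $\Omega_v$. Near a point below $\cS$, the function $v$ is not constant, by \eqref{flat}. This proves the claim. Consequently,
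\begin{equation}\label{lam}
\text{the rescalings of $\lambda$ converge to }\ \mu_v-X\one_{\Omega_v}\ge0 .
\end{equation}

We draw two conclusions. First, let $0\le\zeta\le1$ be supported in $B(0,3/2)$, with $|\nabla^l\zeta|\lesssim D^{-l}$ for $l=1,2$. By \eqref{lam} and compactness, $\lambda(\theta_i\zeta)\ge-o(1)r_i^m$ uniformly in $i\in I$. For $i\notin I$ the function $\chi$ is constant on $B_i$, so $\lambda(\theta_i\zeta)\ge0$. Summing over $i$ gives
\begin{equation}\label{pos}
\lambda(\zeta)\ge-o(1).
\end{equation}

Second, let $\zeta_{y,s}$ be a standard cutoff between $B(y,s)$ and $B(y,2s)$. There are $K\geq1$ and $c>0$ such that, for large $j$, every pair in the sum satisfies
\begin{equation}\label{gain}
\lambda(\zeta_{y,Kr})\ge cr^m .
\end{equation}
If not, we take limits first in $j$ and then as $K\to\infty$, with $c=1/K$. This produces a one-phase $v$ with $\mu_v=X\one_{\Omega_v}$ and $\sup_{B(0,10)}|v-x_-|\ge\ve$, contrary to Lemma \ref{calib}.

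By the $5r$-covering lemma and the bounded overlap of the balls $B(y,r/2)$, we can select pairs from the sum with disjoint balls $B(y,2Kr)$ and with $\sum r^m\gtrsim_K\eta$. Let $\zeta_0$ be a cutoff between $B(0,5/4)$ and $B(0,3/2)$. By \eqref{top}, $\chi\to\one_U$ on $B(0,3/2)$, and so $\lambda(\zeta_0)\to0$. Apply \eqref{pos} to $\zeta_0-\sum\zeta_{y,Kr}$. With \eqref{gain}, this gives $c\sum r^m\le o(1)$, a contradiction.
\end{proof}

\section{A harmonic barrier}\label{sec:bar}

For a sequence $t=(t_i)_{i\in I}$ put $\|t\|^2=\sum t_i^2r_i^m$. For a function $G$ on $\cS$, let $\|G\|_\cS$ be this norm of the sequence $\sup_{\cS\cap2B_i}|G|$. Put $\Omega'=\{f\ge-\tau D\}$.

\begin{prop}\label{barrier}
There is a constant $K$ such that the following holds for small $\ve$ and large $j$. For every nonnegative $t$ with $\|t\|<\infty$ there is a harmonic function $\phi$ on $\{f>-2\tau D\}$ with
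\begin{gather}
\inf_{\cS\cap2B_i}X_e\phi\ge t_i+K^{-1}\sup_{\cS\cap2B_i}|\nabla\phi|,\qquad i\in I,\label{b1}\\
-K\|t\|\,D^{1-m/2}\le\phi\le0\quad\text{on }\Omega' .\label{b2}
\end{gather}
\end{prop}

We use the wavelets of Auscher and Hyt\"onen \cite{AH} on $(\Sigma,\sigma)$. They form an orthonormal basis $\ell_Q^{-m/2}h_Q$ of $L^2(\sigma)$. The sizes $\ell_Q$ belong to a geometric sequence, and the centres $y_Q$ of a given size $\ell$ are $c\ell$-separated. Each $h_Q$ has mean zero. After rescaling to $y_Q=0$ and $\ell_Q=1$, both $h_Q$ and its local H\"older seminorm of some order $2\gamma\le1/4$ decay exponentially. All constants are uniform. We extend $h_Q$ to $\He$ with the same bounds.

Let $A_0$ be a large constant. Call $Q$ \emph{large} if $\ell_Q\ge D(y_Q)/A_0$, and \emph{small} otherwise. For large $Q$,
\begin{equation}\label{large}
\ell_Q+d(p,y_Q)\ge D(p)/A_0,\qquad p\in\He .
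\end{equation}
Write $\|c\|^2=\sum c_Q^2\ell_Q^m$.

\begin{lem}\label{mol}
For each large $Q$ let $M_Q$ be a function on $\cS$ which satisfies $[M_Q]_\cS\le\eta$ after rescaling. Suppose that $|\int M_Q\,d\sigma|\le K'b(y_Q,\ell_Q)\ell_Q^m$. Then $G=\sum c_QM_Q$ satisfies
$$\|G\|_\cS\lesssim_{A_0}(\eta+K'\tau^{1/2})\|c\|,\qquad\|G(p)-G(\bar p)\|_\cS\lesssim_{A_0}\eta\,\tau^\gamma\|c\| .$$
\end{lem}

\begin{proof}
Subtract from each $M_Q$ a multiple of a bump function at its scale, so that its mean vanishes. By almost orthogonality, the corrected sum has $L^2(\sigma)$ norm $\lesssim\eta\|c\|$. By Proposition \ref{carl} and the dual form of the Carleson embedding theorem, the sum of the bumps has norm $\lesssim K'\tau^{1/2}\|c\|$.

Next put $C_\ell(y)=\sum_{\ell_Q=\ell}|c_Q|(1+d(y,y_Q)/\ell)^{-m-1/4}$, so that $\sum_\ell\|C_\ell\|_{L^2(\sigma)}^2\lesssim\|c\|^2$. For $p,q\in\cS\cap3B_i$ and $y\in\Sigma\cap2B_i$, the H\"older bound and \eqref{large} give
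$$|G(p)-G(q)|\lesssim_{A_0}\eta\Big(\frac{d(p,q)}{r_i}\Big)^\gamma\sum_\ell\min\Big(\frac{r_i}\ell,\frac\ell{r_i}\Big)^\gamma C_\ell(y).$$
The last sum is $\lesssim(\sum_\ell C_\ell(y)^2)^{1/2}$. Both claims follow, since $d(p,\bar p)\lesssim\tau r_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{barrier}]
We choose $A_0$, then a small $\eta$, and then $\ve$. Let $H=\sum t_i\tilde\theta_i$, where $\tilde\theta_i$ is a cutoff between $3B_i$ and $4B_i$. Write $H=\sum c_Qh_Q$ on $\Sigma$, so that $\|c\|\lesssim\|t\|$.

\emph{Step 1: small wavelets.} Let $t_i^*$ be the infimum on $\Sigma\cap2B_i$ of the Hardy--Littlewood maximal function of $H$. Then $\|t^*\|\lesssim\|t\|$. If $Q$ is small and $y_Q\in B_i$, the cancellation and decay of $h_Q$ give $|c_Q|\lesssim t_i^*\ell_Q/r_i$. Hence
$$\sum_{Q\text{ small}}|c_Qh_Q(\bar p)|\lesssim A_0^{-1}\sum_{i\in I}t_i^*\big(1+d(\bar p,p_i)/r_i\big)^{-m-1}.$$
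The right side is essentially constant on each Whitney ball. By duality with the maximal function, its norm $\|\cdot\|_\cS$ is $\lesssim A_0^{-1}\|t\|$.

\emph{Step 2: large wavelets.} Consider the functions $h$ on $\He$ which satisfy the bounds of a rescaled wavelet. They form a compact set for $[\,\cdot\,]_{\He}$, and their restrictions to $W$ lie in $\mathcal X$. If $\int_Wh=0$, Lemma \ref{runge} gives $\psi\in\cP$ with $[X_e\psi-h]_W$ as small as we wish. This difference has better decay and regularity than the norm requires. So its norm remains small on $Y_s=\{|x|\le s(1+\|p\|)\}$, for some $s>0$.

By compactness, finitely many $\psi$ and one value of $s$ serve all such $h$, with error $\eta/2$. As $\ve\to0$, the rescaled measures $\sigma$ tend to Lebesgue measure on $W$, so the integrals over $W$ of the rescaled wavelets tend to zero uniformly. For large $Q$, the rescaled slab lies in $Y_{C\tau A_0}$, by \eqref{g} and \eqref{large}.

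Thus, for small $\ve$, we can assign to each large $Q$ a function $\psi_Q(p)=\ell_Q\psi(\delta_{1/\ell_Q}(y_Q^{-1}p))$, with $\psi$ from the finite list. It is harmonic on $\{f>-2\tau D\}$, and after rescaling
$$[X_e\psi_Q-h_Q]_\cS\le\eta,\qquad[\nabla\psi_Q]_\cS\le C_\eta .$$
By \eqref{mean0} and Lemma \ref{graph}(iii), applied after cutting off near the poles,
$$\Big|\int\nabla\psi_Q\,d\sigma\Big|\le C_\eta\,b(y_Q,\ell_Q)\,\ell_Q^m .$$

Put $\phi_t=\sum_{Q\text{ large}}c_Q\psi_Q$. By Step 1 and Lemma \ref{mol},
$$\|X_e\phi_t(p)-H(\bar p)\|_\cS\le\big(CA_0^{-1}+C_{A_0}(\eta+C_\eta\tau^{1/2}+\tau^\gamma)\big)\|t\|\le\tfrac14\|t\| ,$$
and $\|\nabla\phi_t\|_\cS\le K_0\|t\|$ for a constant $K_0$. By the Cauchy--Schwarz inequality and \eqref{large},
$$|\phi_t(p)|^2\lesssim_{\eta}\|c\|^2\sum_{Q\text{ large}}\ell_Q^{2-m}\big(1+d(p,y_Q)/\ell_Q\big)^{-2m}\lesssim_{A_0}\|t\|^2D(p)^{2-m}.$$
In particular, the series converges locally uniformly.

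\emph{Step 3: iteration.} Put $t^0=t$. Given $t^k$, with associated function $H^k$, let
$$t_i^{k+1}=\sup_{\cS\cap2B_i}|X_e\phi_{t^k}(p)-H^k(\bar p)|+\frac1{4K_0}\sup_{\cS\cap2B_i}|\nabla\phi_{t^k}| .$$
Then $\|t^{k+1}\|\le\|t^k\|/2$. On $\cS\cap2B_i$ we have $H^k(\bar p)\ge t_i^k$, and so
$$X_e\phi_{t^k}\ge t_i^k-t_i^{k+1}+\frac1{4K_0}\sup_{\cS\cap2B_i}|\nabla\phi_{t^k}| .$$
Hence $\phi=\sum_k\phi_{t^k}$ satisfies \eqref{b1} and $|\phi|\le K\|t\|D^{1-m/2}$. In particular $\phi\to0$ at infinity.

Suppose that $\phi$ has a positive maximum on $\Omega'$. The field $X_e$ points into $\Omega'$, and $X_e\phi\ge0$ on $\cS$. So the maximum is also attained at an interior point $p$. Then $\phi$ is constant on the ray $p\cdot\R_+e$, which is impossible. This proves \eqref{b2}.
\end{proof}

\section{Proof of Theorem \ref{structure}}\label{sec:proof}

Suppose that $A$ meets every Carleson graph in $|\mu|$ measure zero. Fix a small $\ve$; constants may now depend on it. Since $\{D_0=0\}\subset F$, Proposition \ref{carl} shows that this set is null for large $j$. For each $j,\omega,\Lambda$ we can therefore choose $r_*\le1/j$ with
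\begin{equation}\label{floor}
|\mu|(\{D_0\le2r_*\})\le1/j .
\end{equation}

\emph{Step 1: the exceptional balls are few.} Call $p\in\cS\cap B(0,1)$ \emph{central} if
$$D(p)=\rho(y,r)-d(p,y)\ge r/\Lambda$$
for some pair $(y,r)$ which is not calm. Call $i\in I$ \emph{exceptional} if $B_i$ contains a non-central point of $\cS\cap B(0,1)$. We claim that for any $\eta>0$ we can choose $\Lambda$, and then $\omega$, so that along a subsequence of $j$
\begin{equation}\label{exc}
\sum_{i\text{ exceptional}}r_i^m\le\eta .
\end{equation}

Pick a non-central point $p$ in each exceptional ball. The balls $B(p,D(p)/10)$ have bounded overlap. By \eqref{mass}, it suffices to bound the $|\mu|$ measure of their union. There are four cases.
\begin{itemize}
\item If $D(p)=r_*$, the balls have total measure $o(1)$, by \eqref{floor}.
\item If $D(p)=\dist(p,F)$, they have total measure $o(1)$, by \eqref{top}.
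\item If $D(p)=\rho(y,r)-d(p,y)<r/\Lambda$ for an active pair, the ball lies in the shell \eqref{shell}. By \eqref{active}, the total is $\lesssim1/\Lambda$.
\item Otherwise the ball lies in $B(y,6r)$ for an active non-flat pair, and Lemma \ref{rare} applies.
\end{itemize}
This proves \eqref{exc}.

\emph{Step 2: removing the mass above the slab.} We use Vitushkin's localization. For $B_i$ meeting $\overline B(0,1)$, let $\zeta_i$ be the product of $\theta_i$ with a smooth step function of $f/(\tau r_i)$. We choose it so that $\zeta_i=\theta_i$ on $\{f\ge\tau D/2\}$ and $\supp\zeta_i\subset\{f\ge\tau D/20\}$. By \eqref{g}, $\dist(\supp\zeta_i,F_1)\gtrsim r_i$. Let $q_i=p_i\cdot(-Cr_i\nu)$, with $C$ so large that $\dist(q_i,\cS\cup\Omega)\gtrsim r_i$. Put
$$k_i=\Gamma*(\zeta_i\mu)-\Big(\int\zeta_i\,d\mu\Big)\Gamma(q_i^{-1}\,\cdot\,),\qquad\tilde u=u-\sum_ik_i .$$
The sum is finite, and $\tilde u$ is harmonic in $\{f>\tau D/2\}\cap B(0,1)$.

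By Lemma \ref{tangent}, near $\supp\zeta_i$ the function $u$ differs from a harmonic function by some $w$ of size $o(r_i)$. We have $\zeta_i\mu=\Delta(\zeta_iw)-2\dv(w\nabla\zeta_i)+w\Delta\zeta_i$. Hence $k_i$ is continuous and of size $o(r_i)$ on $\cS\cup\Omega$.

Let $p\in(\cS\cup\Omega)\cap B(0,2)$, and let $y\in F$ be nearest to $p$. Since $d(p,y)\le D(p)\lesssim r_i+d(p,p_i)$, the bound \eqref{marc} gives
$$\sum_{i:\,p\notin2B_i}\big(|k_i|+|\nabla k_i|\big)(p)\lesssim\sum_i\frac{r_i\int\zeta_i\,d|\mu|}{(r_i+d(p,p_i))^{m+1}}\lesssim\int_{B(y,C)}\frac{\dist(q,F_1)}{d(y,q)^{m+1}}\,d|\mu|(q)=o(1).$$
Therefore $\tilde u-u=o(1)$ on $\Omega'\cap\overline B(0,1)$. Moreover, $\tilde u-u$ has oscillation $o(r_i)$ on $\cS\cap2B_i$, uniformly over the $i\in I$ with $B_i$ meeting $B(0,1)$.

\emph{Step 3: the touching point.} Let $\Phi=\|p\|^4+C(1-\exp(-x))$, with $C$ so large that $\Delta\Phi<0$ on $B(0,1)$. Then $\Phi\ge1/16$ on $\overline U\setminus B(0,1/2)$. Fix $p^0=s\nu$, with $s>0$ small, such that $\Phi(p^0)<1/64$.

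Apply Proposition \ref{barrier} with $t_i=1+\sup_{B(0,1)}|\nabla\Phi|$ for exceptional $i$, and $t_i=0$ otherwise. Since $D(p^0)\ge s-o(1)$, we can choose $\eta$ in \eqref{exc} so that $\phi(p^0)\ge-1/64$. This fixes $\Lambda$, $\omega$ and a subsequence of $j$. For $0<\kappa<1$ put
$$T=\kappa(\phi-\Phi),$$
and let $p$ be a minimum point of $\tilde u-T$ on $\Omega'\cap\overline B(0,1)$.

This set converges to $\overline U\cap\overline B(0,1)$, and $\tilde u=o(1)$ on it. Since $\phi\le0$, comparison with $p^0$ shows that $p\in B(0,1/2)$ for large $j$. Where $f>\tau D/2$ we have $\Delta(\tilde u-T)<0$. Hence $|f(p)|\le\tau D(p)$, and so $D(p)=o(1)$. Choose $i\in I$ with $p\in B_i$.

\emph{Step 4: blowing up at the touching point.} Compare $p$ with $p\cdot c\tau D(p)e$. The Lipschitz bound for $u$ and Step 2 give $\kappa\inf_{\cS\cap2B_i}X_e\phi\lesssim1$. By \eqref{b1}, $\nabla T$ is then bounded on $\cS\cap2B_i$.

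Rescale at a point of $F$ within $CD(p)$ of $p$, by a factor comparable to $D(p)$, and pass to a subsequence. Here $\kappa$ may be fixed, or it may tend to zero slowly with $j$. We keep the letters $p,f,D,T$ for the limits, with $T$ normalized by an additive constant. The rescalings of $u$ converge to some $v\in\cT$, with $E_v\subset\{|f|\le C\ve D\}$ as in \eqref{g}. By Step 2, those of $\tilde u$ have the same limit on the slab near $p$, up to constants.

Let $J$ be the segment of the line $p\cdot\R e$ running from $\{f=-\tau D\}$ to $\{f=3\tau D/2\}$. Near $J$ the function $T$ is harmonic, and the restriction of $v-T$ to $\{f\ge-\tau D\}$ has a minimum at $p$. At the lower end of $J$, \eqref{flat} and interior estimates give $\nabla v=-\nu+O(\ve/\tau)$, with a constant independent of $\ve$. Thus
\begin{equation}\label{bottom}
X_ev<0\quad\text{at the lower end of }J .
\end{equation}
We claim that
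\begin{equation}\label{no}
X_eT\text{ cannot be positive on all of }J .
\end{equation}
Suppose that it is. By \eqref{bottom}, the lower end of $J$ is not a minimum point. All minimum points on $J$ are therefore local minima of $v-T$ in $\He$. By \eqref{visc}, none of them lies in $E_v$. The strong maximum principle shows that they form an open and closed subset of $J$. This subset contains $p$, so it contains the lower end, a contradiction.

First keep $\kappa$ fixed. If $i$ were exceptional for infinitely many $j$, then \eqref{b1} would give $X_eT\ge\kappa$ on $J$, contrary to \eqref{no}. So for every $\kappa$, the point $p$ is central for large $j$.

Now let $\kappa\to0$ so slowly that Step 3 still applies and $p$ remains central. Rescale at the non-calm pair $(y,r)$ attached to $p$. This is allowed because $r/\Lambda\le D(p)\le5r$ and $d(p,y)\le5r$. The limit satisfies
\begin{equation}\label{osc}
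\operatorname{osc}_{B(\nu,1/2)}v\ge\omega .
\end{equation}
By \eqref{no}, $\kappa\inf_{\cS\cap2B_i}X_e\phi\to0$. By \eqref{b1}, $T$ is then constant near $J$. In view of \eqref{bottom}, $v$ has a local minimum at $p$.

Work in a neighbourhood of $J$ intersected with $\{f>-\tau D\}$, and let $\mathcal M$ be the set where $v=v(p)$. Suppose that a smooth function $\psi$ has a strict local maximum on $\mathcal M$ at $q$, and that $X_e\psi(q)>0$. Replacing $\psi$ by $\exp(C\psi)$, we may assume that $\Delta\psi>0$ near $q$. For small $t>0$, the function $v-t\psi$ has a local minimum near $q$. This point is not in $E_v$, by \eqref{visc}. It is not outside $E_v$ either, since $\Delta\psi>0$. Hence $X_e\psi(q)\le0$ for every such $\psi$ and $q$.

This is the hypothesis of the Bony--Brezis theorem \cite{B,R}: a closed set is invariant under the forward flow of a Lipschitz vector field that has nonpositive inner product with all its exterior normals. So $\mathcal M$ contains the upper end of $J$. That point lies outside $E_v$, and thus $v$ is constant near it.

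Moving from this point along $X$, we reach the convex set $\{x>1/4\}\cap B(0,20)$ without meeting $E_v$. This convex set also misses $E_v$, and it contains $B(\nu,1/2)$. By analyticity, $v$ is constant on $B(\nu,1/2)$. This contradicts \eqref{osc} and proves Theorem \ref{structure}.\qed

\section{A SIO which is $L^2$-bounded on Carleson graphs}\label{sec:conv}

To complete the characterization we need the following estimate. Its proof is an integration by parts in the manner of \cite{CJS}, with the regularized distance of \cite{DFM}.

\begin{prop}\label{riesz}
If $\Sigma$ is a Carleson graph, then the Riesz transform is bounded in $L^2(\sigma)$.
\end{prop}

\begin{proof}
For $p\in\Omega$ put
$$\varrho(p)=\Big(\int d(p,q)^{-m-1}d\sigma(q)\Big)^{-1}\approx\dist(p,\Sigma),\qquad N=\nabla\varrho,\qquad b(p)=b(\bar p,\dist(p,\Sigma)).$$
Then $b^2\varrho^{-1}dp$ is a Carleson measure on $\Omega$. Let $G$ be a component of $\int\nabla\Gamma(q^{-1}p)\,d\sigma(q)$ or of $\int\nabla\Gamma(p^{-1}q)\,d\sigma(q)$, defined modulo constants. In the second case $\Delta G=0$. In the first case $\Delta G=\pm2ZG'$, where $G'$ is another component.

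If $\Sigma$ is a vertical plane, then $\varrho$ is affine. Also $G$ is constant, because integration in $z$ turns both kernels into multiples of the Euclidean Riesz kernel of $\R^{2n}$. In general, Lemma \ref{graph}(iii) therefore gives
$$|\nabla N|\lesssim b/\varrho,\qquad|\nabla^kG|\lesssim_k b/\varrho^k\quad(k\ge1),\qquad|N|\gtrsim1\ \text{ where $b$ is small}.$$

Write $P\equiv0$ if $P=\dv V+Q$, where $V$ is a horizontal field, $|V|\lesssim b$ and $|Q|\lesssim b^2/\varrho$. This property survives multiplication by smooth functions of $N$. It follows that if $|P|\lesssim b/\varrho$ and $|N|^2P\equiv0$, then $P\equiv0$.

If $P$ is a derivative of $G$ of order $k\ge1$, with $Z$ counted twice, then $\varrho^kX_iP\equiv-k\varrho^{k-1}N_iP$. Hence $\varrho^2X_kX_lX_iG\equiv2N_kN_lX_iG$, which is symmetric in $k$ and $l$. Taking the commutator gives
$$0\equiv\varrho^2ZX_iG=\varrho^2X_iZG\equiv-2\varrho N_iZG,$$
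and so $\varrho ZG\equiv0$. Consequently $N_iX_kG\equiv-\varrho X_iX_kG\equiv N_kX_iG$, and $N\cdot\nabla G\equiv-\varrho\Delta G\equiv0$. Thus $|N|^2X_kG\equiv N_k\,N\cdot\nabla G\equiv0$. We conclude that
\begin{equation}\label{div}
XG=\dv V+Q,\qquad|V|\lesssim b,\qquad|Q|\lesssim b^2/\varrho .
\end{equation}

Put $G_t(y)=G(y\cdot t\nu)$. Fix $t<R$, and let $M$ be the supremum of
$$r^{-m}\int_{B(y,r)}|G_t-G_r(y)|^2\,d\sigma$$
over $y\in\Sigma$ and $t\le r\le R$. It is finite because $|\nabla G|\lesssim1/\varrho$. Fix such a ball $B=B(y,r)$ and normalize $G_r(y)=0$. Then $|G|\lesssim\log(Cr/\varrho)$ near $B$, and $\int_{CB}G_t^2\,d\sigma\lesssim(1+M)r^m$.

Let $\zeta$ be a cutoff at scale $r$ which equals $1$ on $B$. Let $\chi$ be a smooth step function of $\varrho/t$, equal to $0$ near $\Sigma$ and to $1$ far from it. On the support of $\nabla\chi$ we have $G(p)=G_t(\bar p)+O(1)$. Integrating along $X$-lines gives
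$$\int\zeta G_t^2\,d\sigma=\int_\Omega\zeta G^2X\chi+O\big((1+M^{1/2})r^m\big).$$
By \eqref{div},
$$\int_\Omega\zeta G^2X\chi=-\int\chi G^2X\zeta+2\int V\cdot\nabla(\chi\zeta G)-2\int\chi\zeta GQ .$$
The first integral on the right is $O(r^m)$. The second is $O((1+M^{1/2})r^m)$, because $|V||\nabla G|\lesssim b^2/\varrho$. In the third, $|G(p)|$ is at most $C(1+M^{1/2})$ plus the mean of $|G_t|$ on $\Sigma\cap B(\bar p,\varrho(p))$. The Carleson embedding theorem bounds it by $C(1+M^{1/2})r^m$ as well. Hence $M\lesssim1+M^{1/2}$, and $M\lesssim1$ uniformly in $t$ and $R$.

Let $\mathcal R_t$ be the smooth truncation at scale $t$ of the relevant component of the Riesz transform or of its adjoint. For $r\geq t$ we have $\mathcal R_t\one_{2B}=G_t-G_r(y)+O(1)$ on $B$. For $r<t$ this function is bounded. Thus $\int_B|\mathcal R_t\one_{2B}|^2d\sigma\lesssim\sigma(B)$ for all balls, and the $T1$ theorem on spaces of homogeneous type \cite{Ch} finishes the proof.
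\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{riesz}, with $E'=E\cap\Sigma$, shows that (2) implies (3).

By \cite[Theorem 5.1]{CFO} and \cite[Section 5]{CLZ2}, if a nonzero measure with $m$-growth has $L^2$-bounded Riesz transform, and its support has finite $\cH^m$ measure, then its support is not removable. So (3) implies (1).

Assume (1). Let $u$ be Lipschitz on an open set, harmonic off $E$, and not harmonic. Given a test function $\zeta$, cover $E\cap\supp\zeta$ efficiently by small balls. We get cutoffs $\chi$, equal to $1$ near this set, whose supports have arbitrarily small volume and which satisfy $\int|\nabla\chi|\lesssim\cH^m(E\cap\supp\zeta)+o(1)$. Since $\Delta u(\zeta)=-\int\nabla u\cdot\nabla(\chi\zeta)$, it follows that
$$|\Delta u(\zeta)|\lesssim\|\zeta\|_\infty\,\cH^m(E\cap\supp\zeta).$$
Hence $\mu=\Delta u$ is a nonzero measure with bounded density with respect to $\cH^m|_E$. By \eqref{lower} and the density theorems for Hausdorff measure, \eqref{dens} holds $|\mu|$-almost everywhere. Theorem \ref{structure} now gives (2).
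\end{proof}

\end{document}
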